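\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Mean Curvature Flows and Regularity of Incompressible Elastic Deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be an area preserving map that locally minimizes the neo-Hookean energy of a periodic planar body under a smooth body force. We prove that $f$ is a smooth diffeomorphism and solves the equilibrium equations with a smooth pressure. The force may be large, and $f$ is only assumed to have finite energy. A corollary is a regularity theorem for a body confined to a frictionless rectangular box.
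\end{abstract}

\section{Introduction}

Let $\Gamma$ be a lattice in $\R^2$, let $T=\R^2/\Gamma$, and let $L$ be a linear map with $\det L=1$. The periodic deformations of an incompressible planar body form the class
\[
\A=\{f\in W^{1,2}_{loc}(\R^2;\R^2): f-Lx \text{ is $\Gamma$-periodic},\ \det Df=1 \text{ a.e.}\},
\]
and their neo-Hookean energy is
\[
I(f)=\int_T \Big(\frac12|Df|^2+G(x,f)\Big)\,dx .
\]
The potential $G(x,y)$ of the body force is measurable in $x$ and $C^1$ in $y$. We assume that $G(x+\gamma,y+L\gamma)=G(x,y)$ for $\gamma\in\Gamma$, that $G(x,Lx)$ is bounded, and that $|G_y|\le K$. We call $f\in\A$ a {\it local minimizer} if $I(g)\geq I(f)$ for all $g\in\A$ close to $f$ in $W^{1,2}$.

Ball \cite{ba1} proved the existence of minimizers for energies of this kind. Whether minimizers are smooth, and whether they satisfy the equilibrium equations, are basic open problems of nonlinear elasticity \cite{ba2}. They are also the motivation for the Ball--Evans approximation problem, see \cite{he}. For the planar incompressible model, Bauman--Owen--Phillips \cite{bop} proved smoothness of equilibria in $W^{2,r}$, $r>2$. Evans--Gariepy \cite{eg} proved partial regularity of Lipschitz minimizers under a nondegeneracy condition. Chaudhuri--Karakhanyan \cite{ck} constructed the pressure when $Df$ has additional integrability, and Karakhanyan \cite{ka} gave further sufficient conditions for regularity. As far as we know, every earlier regularity theorem for this model with large loads assumes more than finite energy. The equations alone are not enough locally, since $z\mapsto z^2/(\sqrt2|z|)$ is an area preserving Lipschitz equilibrium that is not $C^1$, see \cite{be}.

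In this paper, we answer both questions for periodic bodies.

\vskip 10pt \noindent {\bf Theorem A.} {\it Let $f\in \A$ be a local minimizer of $I$. Then $f$ is a $C^{1,\alpha}$ diffeomorphism of $\R^2$ for some $\alpha>0$, and $f\in W^{2,2}_{loc}$. There is a pressure $p\in W^{1,2}(T)\cap C^\alpha(T)$ such that
\begin{equation}\label{EL}
\Delta f-(\cof Df)\nabla p=G_y(x,f).
\end{equation}
If $U$ is open and $G$ is smooth on $U\times\R^2$, then $f$ and $p$ are smooth on $U$.} \vskip 10pt

The proof also applies to a body that slides along rigid walls. Let $Q$ be a closed rectangle with sides parallel to the axes and outer normal $\nu$. Let $L$ be positive and diagonal with $\det L=1$, and let $G$ be smooth on $Q\times\R^2$ with $G_y$ bounded.

\vskip 10pt \noindent {\bf Corollary A.} {\it Among the maps $f\in W^{1,2}(Q;\R^2)$ with $\det Df=1$ and $(f-Lx)\cdot\nu=0$ on $\partial Q$, the neo-Hookean energy has a minimizer. Every local minimizer is a $C^{1,\alpha}$ diffeomorphism of $Q$ onto $LQ$, and is a smooth solution of (\ref{EL}) in the interior.} \vskip 10pt

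We do not treat prescribed boundary displacements. The first step of our argument is global, and the problem with such data remains open.

The main difficulty is to produce competitors that satisfy the constraint, since a mollification of $f$ does not. We use the discovery of Tsui and Wang \cite{tw} that the mean curvature flow of a graph preserves the area decreasing condition. We rescale the target at each point so that the map lies exactly at their threshold. The resulting flow preserves $\det Df\le1$ in an integral sense, which survives for $W^{1,2}$ data. On a torus this inequality forces $\det Df=1$. The flow also dissipates the Dirichlet energy at a rate that controls $D^2f$, and a minimizer cannot afford much dissipation.

On area preserving maps our flow is the one studied by Wang \cite{wa}. Andrews--Carapetis \cite{ac} studied a different flow of diffeomorphisms of flat tori, in which the rotation angle $\theta$ below also appears. Estimating a minimizer by the dissipation along an auxiliary flow is the flow interchange technique of Matthes--McCann--Savar\'e \cite{mms}. The combination $\frac12|Df|^2-p$ in \S 6 goes back to \cite{bop}.

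\section{Preliminaries}

In this section, we introduce the flow and collect the facts that we quote. For a map $g:\R^2\to\R^2$ we write
\[
P=Dg,\qquad J=\det P,\qquad u=\tfrac12|P|^2,
\]
and $\lambda_1\ge\lambda_2$ for the singular values of $P$. The subscripts $1,2$ on $g,f,u,J,\theta,p,z$ denote partial derivatives. We identify $da\wedge db$ with the function $a_1b_2-a_2b_1$, and put $\nabla^\perp\theta=(\theta_2,-\theta_1)$. Integrals and norms are over $T$ unless indicated. For a symmetric matrix $B$, set
\[
B:D^2g=B^{ij}g_{ij},\qquad \D_B=B^{ij}g_{ik}\cdot g_{jk}.
\]

If the metric of the target is multiplied by $c>0$, the mean curvature flow of the graph of $g$ is $\partial_tg=(I+cP^TP)^{-1}:D^2g$, and the area decreasing condition of \cite{tw} reads $c\lambda_1\lambda_2<1$. Where $J>0$ we take $c=1/J$ and define
\[
A=A(P)=(I+J^{-1}P^TP)^{-1},\qquad \D=\D_{A(P)}.
\]
Let $\theta$ be the argument of $(g^1_1+g^2_2)+i(g^2_1-g^1_2)$. This number has modulus $\lambda_1+\lambda_2$, so $d\theta$ is well defined where $J>0$.

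At such a point we rotate the domain and the target so that $P={\rm diag}(\lambda_1,\lambda_2)$. We call this a {\it singular frame}. In it,
\begin{equation}\label{frame}
\begin{gathered}
A=\frac{{\rm diag}(\lambda_2,\lambda_1)}{\lambda_1+\lambda_2},\qquad
\theta_k=\frac{g^2_{1k}-g^1_{2k}}{\lambda_1+\lambda_2},\\
u_k=\lambda_1g^1_{1k}+\lambda_2g^2_{2k},\qquad J_k=\lambda_2g^1_{1k}+\lambda_1g^2_{2k}.
\end{gathered}
\end{equation}
In particular $A$ has trace one, and
\[
\D=\frac{\lambda_2}{\lambda_1+\lambda_2}|g_{11}|^2+|g_{12}|^2+\frac{\lambda_1}{\lambda_1+\lambda_2}|g_{22}|^2 .
\]
With $R=\sqrt{\lambda_1/\lambda_2}=\lambda_1/\sqrt J$, it follows that
\begin{equation}\label{bounds}
\begin{gathered}
|g_{11}|\le CR\sqrt\D,\qquad |g_{12}|+|g_{22}|\le C\sqrt\D,\qquad |\nabla\theta|\le CR\lambda_1^{-1}\sqrt\D,\\
|u_1|\le C\lambda_1R\sqrt\D,\qquad |u_2|+|\nabla J|\le C\lambda_1\sqrt\D .
\end{gathered}
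\end{equation}

We use three known results.

\smallskip\noindent
(a) {\it Decomposition} \cite[Lemma 1.2]{fmp}. Let $g^{(k)}$ be bounded in $W^{1,2}$ of a bounded open set. After passing to a subsequence, there are $h^{(k)}$, bounded in $W^{1,2}$, such that $|Dh^{(k)}|^2$ is equi-integrable and the measure of the set where $(h^{(k)},Dh^{(k)})\ne(g^{(k)},Dg^{(k)})$ tends to zero.

\smallskip\noindent
(b) {\it Lipschitz truncation} \cite{af}. Let $a\in W^{1,1}(T)$ with $|\nabla a|\le w$, and let $Mw$ be the maximal function of $w$. For each $s>0$ there is a $Cs$-Lipschitz function $a^s$ on $T$ that equals $a$ almost everywhere on $\{Mw\le s\}$.

\smallskip\noindent
(c) {\it Growth of Sobolev constants} \cite[Lemmas 7.12 and 7.16]{gt}. On a flat two-torus, if $m\ge2$ and $\frac1q=\frac12+\frac1{2m}$, then $\|a-\bar a\|_m\le C\sqrt m\,\|\nabla a\|_q$. Here $\bar a$ is the mean of $a$, and $C$ is independent of $m$.

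\section{Evolution of the energy and the Jacobian}

In this section, we derive the two identities on which the paper rests. The first uses only that the coefficients have trace one. It is classical in the theory of planar equations, see \cite{kr}. Let $\W$ be the space of periodic $v\in L^2(0,1;W^{2,2})$ with $\partial_tv\in L^2(0,1;L^2)$. It embeds in $C([0,1];W^{1,2})$.

\begin{pro}\label{energy}
If $B\ge0$ is symmetric with trace one, then $|B:D^2g|^2\le\D_B$ and
\begin{equation}\label{trace}
\Delta g\cdot(B:D^2g)=\D_B+\sum_\alpha dg^\alpha_1\wedge dg^\alpha_2 .
\end{equation}
If $B(x,t)$ is a measurable field of such matrices, $g-Lx\in\W$, and $\partial_tg=B:D^2g$, then
\begin{equation}\label{diss}
\int u(t)+\int_0^t\!\!\int\D_B=\int u(0),\qquad \|g(t)-g(0)\|_2^2\le t\int_0^t\!\!\int\D_B .
\end{equation}
\end{pro}

\begin{proof}
Rotate so that $B={\rm diag}(b,1-b)$. Then
\[
\D_B=b|g_{11}|^2+|g_{12}|^2+(1-b)|g_{22}|^2 .
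\]
The inequality follows by convexity, and both sides of (\ref{trace}) equal $b|g_{11}|^2+g_{11}\cdot g_{22}+(1-b)|g_{22}|^2$. The last term of (\ref{trace}) has integral zero. Since $\frac d{dt}\int u=-\int\Delta g\cdot\partial_tg$, we obtain (\ref{diss}).
\end{proof}

\begin{pro}\label{jac}
Where $J>0$, we have
\begin{equation}\label{flux}
(\cof P)^T(A:D^2g)=A\nabla J-J\nabla^\perp\theta .
\end{equation}
\end{pro}

\begin{proof}
In a singular frame, $\lambda_1+\lambda_2$ times the two components of the left side are
\begin{align*}
\lambda_2(\lambda_2g^1_{11}+\lambda_1g^1_{22})&=\lambda_2J_1-J(g^2_{12}-g^1_{22}),\\
\lambda_1(\lambda_2g^2_{11}+\lambda_1g^2_{22})&=\lambda_1J_2+J(g^2_{11}-g^1_{12}).
\end{align*}
Now use (\ref{frame}).
\end{proof}

Since $\partial_tJ=\dv((\cof P)^T\partial_tg)$, a smooth solution of $\partial_tg=A:D^2g$ satisfies
\[
\partial_tJ=\dv(A\nabla J)-dJ\wedge d\theta .
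\]
The maximum principle for this equation is the preservation property of \cite{tw}, at all thresholds simultaneously. The divergence structure allows us to prove it by integration.

\section{Preserving the area constraint}

In this section, we start the flow from an arbitrary $f\in\A$. The matrix $A$ degenerates when $P$ is large or $J$ is small, so we work with approximations.

Let $\chi_k$ be a continuous function of $(J,u)$ with values in $[0,1]$. We require that $\chi_k=1$ where $J\ge1$ and $u\le e^{2k}$, and that $\chi_k=0$ where $J\le\frac12$ or $u\ge e^{3k}$. Put
\[
B_k(P)=\chi_kA(P)+\tfrac12(1-\chi_k)I .
\]
Each $B_k$ is continuous, uniformly positive, and of trace one. Since $A\le I$, we have $B_k\ge\frac12A$ where $J>0$.

\begin{lem}\label{exist}
For each $k$ there is $g=g^{(k)}$ with $g-Lx\in\W$ and
\[
\partial_tg=B_k(Dg):D^2g,\qquad g(0)=f .
\]
\end{lem}

\begin{proof}
Let $B(x,t)\ge cI$ be measurable and symmetric with trace one, where $c>0$. Multiplying $\partial_tv-B:D^2v$ by $-\Delta v$ and using (\ref{trace}) gives
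\[
\|v\|_{\W}\le C(c)\big(\|\partial_tv-B:D^2v\|_{L^2}+\|v(0)\|_{W^{1,2}}\big).
\]
By the method of continuity, starting from $B=\frac12I$, the linear problem is uniquely solvable in $\W$.

Given $w\in L^2(0,1;W^{1,2})$, let $Sw$ be the solution with $B=B_k(L+Dw)$, zero right side, and initial value $f-Lx$. The range of $S$ is bounded in $\W$, hence precompact in $L^2(0,1;W^{1,2})$. If $w^{(j)}\to w$, the coefficients converge boundedly almost everywhere along a subsequence. Every weak limit of $Sw^{(j)}$ in $\W$ therefore solves the limiting problem and equals $Sw$. Thus $S$ is continuous, and Schauder's theorem gives a fixed point.
\end{proof}

\begin{lem}\label{entropy}
For each $t\in[0,1]$, $(\det Dg^{(k)}(t)-1)_+\to0$ in measure as $k\to\infty$.
\end{lem}

\begin{proof}
Fix a smooth convex $\varphi$ that vanishes on $(-\infty,1]$, is positive on $(1,\infty)$, and has $\varphi''$ supported in $[1,2]$. Then $\varphi'$ is bounded and $\varphi(s)\le Cs$ for $s\ge1$. Fix a smooth $\eta_0:\R\to[0,1]$ with $\eta_0=1$ on $(-\infty,1]$ and $\eta_0=0$ on $[2,\infty)$. Put $\eta(u)=\eta_0(k^{-1}\log u)$, so that
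\[
u|\eta'|+u^2|\eta''|\le C/k .
\]
The function $W(P)=\varphi(J)\eta(u)$ is smooth with compact support. On its support $J\ge1$ and $B_k=A$.

Write $V=\partial_tg$. Mollification in $x$ justifies the formula
\[
\frac d{dt}\int W(Dg)=-\int\dv\big(W'(Dg)\big)\cdot V .
\]
Here $W'=\varphi'\eta\cof P+\varphi\eta'P$ and $\dv\cof P=0$, so
\begin{equation}\label{four}
\begin{split}
\dv(W')\cdot V={}&\varphi''\eta\,\nabla J\cdot(\cof P)^TV
+\varphi'\eta'\big(\nabla u\cdot(\cof P)^TV+\nabla J\cdot P^TV\big)\\
&+\varphi\eta''\,\nabla u\cdot P^TV+\varphi\eta'\,\Delta g\cdot V .
\end{split}
\end{equation}
On the support of $W$ we have $|V|\le\sqrt\D$. By (\ref{bounds}) and $\lambda_2R\le\lambda_1$,
\begin{gather*}
|\nabla u\cdot(\cof P)^TV|\le(\lambda_2|u_1|+\lambda_1|u_2|)|V|\le Cu\D,\qquad |\nabla J\cdot P^TV|\le Cu\D,\\
|\nabla u\cdot P^TV|\le CuR\D,\qquad |\Delta g\cdot V|\le CR\D .
\end{gather*}
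Moreover $\varphi R\le CJR\le Cu$. Hence the last three terms of (\ref{four}) are bounded by $C\D/k$.

By Proposition \ref{jac}, the first term of (\ref{four}) is
\[
\varphi''\eta\,A\nabla J\cdot\nabla J-\eta\,d\Lambda(J)\wedge d\theta,\qquad
\Lambda(s)=\int_1^s\sigma\varphi''(\sigma)\,d\sigma .
\]
The function $\Lambda$ is bounded, and $\eta\Lambda\,d\theta$ is a smooth compactly supported form on the space of matrices. The pull-back of its differential by a $W^{1,2}$ map on $T$ has integral zero. Therefore
\[
-\int\eta\,d\Lambda\wedge d\theta=\int\Lambda\eta'\,du\wedge d\theta .
\]
Where $J\ge1$, (\ref{bounds}) gives $|du\wedge d\theta|\le CR^2\D\le Cu\D$. So this integrand is also bounded by $C\D/k$, and it vanishes unless $B_k=A$.

We have shown that $\frac d{dt}\int W\le\frac Ck\int\D_{B_k}$. Initially $J=1$ and $W=0$. By (\ref{diss}),
\[
\int\varphi(J)\eta(u)\le\frac Ck\|Df\|_2^2
\]
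at every time. Finally, $\eta=1$ outside the set $\{u>e^k\}$, whose measure is at most $e^{-k}\|Df\|_2^2$.
\end{proof}

\begin{lem}\label{limit}
For each $t\in[0,1]$, every weak limit in $W^{1,2}$ of a subsequence of $g^{(k)}(t)$ belongs to $\A$.
\end{lem}

\begin{proof}
Let $g$ be the limit. Apply (a) of \S 2 on a fundamental domain. The resulting maps $h^{(k)}$ also converge weakly to $g$, so their Jacobians converge to $\det Dg$ as distributions. These Jacobians are equi-integrable, so Lemma \ref{entropy} gives $(\det Dh^{(k)}-1)_+\to0$ in $L^1$. Hence $\det Dg\le1$. Since $g-Lx$ is periodic, the mean of $\det Dg$ is $\det L=1$. Thus $\det Dg=1$ almost everywhere.
\end{proof}

\section{Estimating the second derivatives}

From now on $f$ is a local minimizer, and $P,u,\theta,\D$ refer to $f$. In this section, we compare $f$ with the maps constructed above.

\begin{pro}\label{second}
We have $f\in W^{2,1}_{loc}$ and $\int\D<\infty$.
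\end{pro}

\begin{proof}
By (\ref{diss}), for $t\le\tau$ the maps $g=g^{(k)}(t)$ and their weak limits satisfy
\begin{equation}\label{close}
\|Dg\|_2\le\|Df\|_2,\qquad \|g-f\|_2^2\le\tau\|Df\|_2^2 .
\end{equation}
As $\tau\to0$, any maps satisfying (\ref{close}) converge to $f$ weakly in $W^{1,2}$. By the first inequality they converge strongly. Thus for small $\tau$ they all lie in the neighborhood in which $f$ minimizes.

Fix such a $\tau$. Pass to a subsequence along which $g^{(k)}(\tau)$ converges weakly to some $g$, and $\int_0^\tau\!\int\D_{B_k}$ converges to some $d$. By Lemma \ref{limit}, $g\in\A$. By (\ref{diss}),
\[
0\le I(g)-I(f)\le-d+K\|g-f\|_1\le-d+K\sqrt{|T|\tau d}.
\]
Hence $d\le K^2|T|\tau$. We can therefore choose $k$ and $t\in(0,\tau)$ such that $g^{(k)}(t)\in W^{2,2}_{loc}$ and $\int\D_{B_k}\le K^2|T|+1$ at time $t$.

For a matrix valued function $X$, write $A[\nabla X]=A^{ij}\partial_iX\cdot\partial_jX$. Let $\tau\to0$ and recall that $B_k\ge\frac12A$. We obtain $P^{(j)}\in W^{1,2}(T)$ with $P^{(j)}\to P$ almost everywhere and
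\begin{equation}\label{uniform}
\int_{\{\det P^{(j)}>0\}}A(P^{(j)})[\nabla P^{(j)}]\le C .
\end{equation}

Choose $\beta\in C_c^\infty(\frac12,2)$ with $\beta=1$ near $1$. For $N\geq1$ put
\[
\Psi_N(X)=\beta(\det X)\,\eta_0(|X|^2/N)\,X .
\]
On the support of $\Psi_N$ the matrix $A$ is uniformly positive. So $\Psi_N(P^{(j)})$ is bounded in $W^{1,2}$, and converges weakly to $\Psi_N(P)$.

Let $E$ be a set on which $P$ is bounded and $P^{(j)}\to P$ uniformly. For large $j$, the determinant of $P^{(j)}$ is close to $1$ on $E$, so $|\Psi_N'(P^{(j)})|\le C$ there, with $C$ independent of $N$ and $E$. Also $A(P^{(j)})\to A(P)$ uniformly on $E$. By (\ref{uniform}) and lower semicontinuity, $\int_EA(P)[\nabla\Psi_N(P)]\le C$. Egorov's theorem then gives
\[
\int A(P)[\nabla\Psi_N(P)]\le C\qquad\text{for all }N .
\]
Since $A(P)\ge(4u)^{-1}I$, the functions $u^{-1/2}\nabla\Psi_N(P)$ are bounded in $L^2$. As $u\in L^1$, a subsequence of $\nabla\Psi_N(P)$ converges weakly in $L^1$. Since $\Psi_N(P)\to P$ in $L^2$, we get $P\in W^{1,1}$. Finally $\nabla P=\nabla\Psi_N(P)$ almost everywhere on $\{|P|^2<N\}$, so $\int\D\le C$.
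\end{proof}

Write $\lambda=\lambda_1$. Since $J=1$, we have $\lambda_2=1/\lambda$, $R=\lambda$ and $1\le u\le\lambda^2\le2u$. By (\ref{bounds}),
\begin{equation}\label{one}
|D^2f|\le C\lambda\sqrt\D,\qquad |\nabla\log u|+|\nabla\theta|\le C\sqrt\D .
\end{equation}
So $\log u\in W^{1,2}(T)$, and Trudinger's inequality gives $u\in L^m$ for all $m<\infty$. It follows that $D^2f\in L^r$ for all $r<2$.

We can now derive the equilibrium equations. Put $F=G_y(x,f)$. Let $\xi$ be a smooth periodic divergence free vector field with flow $\Phi_s$. Then $f\circ\Phi_s\in\A$, and differentiating $I(f\circ\Phi_s)$ at $s=0$ gives
\begin{equation}\label{var}
0=\int P^TP:D\xi+F\cdot P\xi=-\int P^T(\Delta f-F)\cdot\xi .
\end{equation}
Here we used $\dv(P^TP)=P^T\Delta f+\nabla u$. Hence $P^T(\Delta f-F)=\nabla p$ for a periodic $p$, with $p\in W^{1,r}$ for all $r<2$. This is (\ref{EL}).

\section{Bounding the gradient}

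In this section, we show that $u$ is bounded. Put $h=(\D+K^2)^{1/2}\in L^2$. We first improve the integrability of $u$ by splitting it into two parts. One is estimated in the domain and the other in the target.

\begin{lem}\label{growth}
We have $\|u\|_m=o(m)$ as $m\to\infty$. In particular $e^u\in L^1$.
\end{lem}

\begin{proof}
Let $z=u-p$. Since $\nabla p=P^T(\Delta f-F)$,
\[
z_1=f_2\cdot f_{12}-f_1\cdot f_{22}+f_1\cdot F,\qquad
z_2=f_1\cdot f_{12}-f_2\cdot f_{11}+f_2\cdot F .
\]
In a singular frame $|f_1|=\lambda$ and $|f_2|=1/\lambda$. So (\ref{bounds}) gives $|\nabla z|\le C\lambda h$.

The map $f$ lies in $W^{1,m}$ for $m>2$. It induces a continuous map of degree one from $T$ onto $T'=\R^2/L\Gamma$. Since $J=1$ and $|T|=|T'|$, the area formula shows that almost every point has exactly one preimage, and that $f$ preserves measure. Thus every measurable function $a$ on $T$ can be written as $\hat a\circ f$, where $\hat a$ has the same distribution as $a$. For a smooth vector field $\xi$ on $T'$, the Piola identity and (\ref{EL}) give
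\[
\int p\,(\dv\xi)(f)=\int p\,\dv\big((\cof P)^T\xi(f)\big)=-\int(\Delta f-F)\cdot\xi(f).
\]
Hence $(\nabla\hat p)\circ f=\Delta f-F$, which is bounded by $C\lambda h$.

Apply (c) of \S 2 to $z$ on $T$ and to $\hat p$ on $T'$. Since $u=z+p$, we obtain
\[
\|u\|_m\le C+C\sqrt m\,\|\lambda h\|_q,\qquad \frac1q=\frac12+\frac1{2m}.
\]
Given $\epsilon>0$, write $h=h'+h''$ with $\|h'\|_2\le\epsilon$ and $h''$ bounded. H\"older's inequality gives
\[
\|\lambda h\|_q\le\epsilon\|\lambda\|_{2m}+C_\epsilon\le2\epsilon\|u\|_m^{1/2}+C_\epsilon .
\]
As $\|u\|_m$ is finite, it follows that $\|u\|_m\le C\epsilon^2m+C_\epsilon\sqrt m$, with $C$ independent of $\epsilon$. This proves the first claim. The second follows from the power series of $e^u$.
\end{proof}

Next we localize the dissipation identity. Let $V=A:D^2f$. By (\ref{flux}) with $J=1$ and by (\ref{EL}), we have $(\Delta f-F)\cdot V=-dp\wedge d\theta$. Combining this with (\ref{trace}) gives
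\[
\D=F\cdot V-dp\wedge d\theta-\sum_\alpha df^\alpha_1\wedge df^\alpha_2\qquad\text{a.e.}
\]
Put $n^\alpha_i=f^\alpha_i/\sqrt u$. Then
\[
df^\alpha_1\wedge df^\alpha_2=\tfrac12\,d(un^\alpha_1)\wedge dn^\alpha_2-\tfrac12\,d(un^\alpha_2)\wedge dn^\alpha_1 .
\]
Therefore
\begin{equation}\label{structure}
\D=F\cdot V-\sum_{i=1}^5da_i\wedge\beta_i\qquad\text{a.e.},
\end{equation}
where each $a_i$ is one of $p$, $\pm\frac12un^\alpha_j$, and each $\beta_i$ is one of $d\theta$, $dn^\alpha_j$. The forms $\beta_i$ are closed. For $d\theta$ this holds because $e^{i\theta}\in W^{1,2}$. By (\ref{one}) and (\ref{EL}),
\begin{equation}\label{ab}
|\nabla a_i|\le Cuh,\qquad|\beta_i|\le Ch .
\end{equation}

We do not yet know that the individual terms $da_i\wedge\beta_i$ are integrable, although their sum is. Lemma \ref{growth} is just strong enough to allow integration by parts. This is a borderline argument of the kind introduced by Iwaniec--Sbordone \cite{is}.

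\begin{lem}\label{parts}
For every smooth $\zeta$ on $T$ and all constants $c_i$,
\[
\int\zeta\sum_ida_i\wedge\beta_i=-\sum_i\int(a_i-c_i)\,d\zeta\wedge\beta_i .
\]
\end{lem}

\begin{proof}
Let $w=Cuh$ as in (\ref{ab}), and let $\Theta(s)=s^2/\log^2(e+s)$. Where $u\le2\log(e+w)$ we have $\Theta(w)\le Ch^2$. Elsewhere $w\le e^{u/2}$, so $\Theta(w)\le e^u$. Thus $\Theta(w)\in L^1$.

Let $v=Mw$. Integrating the weak type estimate $|\{v>s\}|\le Cs^{-1}\int_{\{w>s/2\}}w$ against $\Theta'(s)$ gives $\Theta(v)\in L^1$. By Fubini's theorem and the Cauchy--Schwarz inequality,
\[
\int_e^\infty\Big(s\int_{\{v>s\}}h\Big)\frac{ds}{s\log s}\le C\int\frac{hv}{\log(e+v)}<\infty .
\]
Since $\int_e^\infty ds/(s\log s)=\infty$, there is a sequence $s\to\infty$ along which $s\int_{\{v>s\}}h\to0$.

Let $a_i^s$ be the truncations from (b) of \S 2. They are Lipschitz, and the $\beta_i$ are closed $L^2$ forms, so the asserted formula holds with $a_i^s$ in place of $a_i$. Its left side is then
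\[
\int_{\{v\le s\}}\zeta\sum_ida_i\wedge\beta_i+O\Big(s\int_{\{v>s\}}h\Big).
\]
This converges along our sequence, because the sum is integrable by (\ref{structure}). For the right side, note that
\[
\|\nabla(a_i^s-a_i)\|_1\le C\int_{\{v>s\}}v\to0,
\]
and that $a_i^s=a_i$ on most of $T$. The Sobolev inequality gives $a_i^s\to a_i$ in $L^2$.
\end{proof}

\begin{pro}\label{holder}
The function $u$ is bounded, and $Df$ and $p$ are H\"older continuous.
\end{pro}

\begin{proof}
We use Widman's hole filling \cite{wi}, at first with a constant that grows slowly. Consider small balls $B_r$ with a common center, and put
\[
H(r)=\int_{B_r}h^2,\qquad\mu(r)=r^{-1}\|u\|_{L^2(B_{2r})} .
\]
All estimates below are uniform in the center. Let $S=B_{2r}\setminus B_r$ and let $c_i$ be the mean of $a_i$ on $S$. By the Sobolev--Poincar\'e inequality and (\ref{ab}),
\[
\|a_i-c_i\|_{L^2(S)}\le C\|\nabla a_i\|_{L^1(S)}\le Cr\mu(r)\|h\|_{L^2(S)} .
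\]
Multiply (\ref{structure}) by a cutoff $\zeta$ that equals $1$ on $B_r$, is supported in $B_{2r}$, and has $|\nabla\zeta|\le C/r$. Since $|F\cdot V|\le\frac12\D+\frac12K^2$, Lemma \ref{parts} gives
\begin{equation}\label{hole}
H(r)\le C\mu(r)\big(H(2r)-H(r)\big)+Cr^2 .
\end{equation}

H\"older's inequality gives $\mu(r)\le Cr^{-2/m}\|u\|_m$. Taking $m=\log(1/r)$ and using Lemma \ref{growth}, we find $\mu(r)=o(\log(1/r))$. Let $H_k=H(2^{-k})$. For large $k$, (\ref{hole}) implies $H_{k+1}\le\frac k3(H_k-H_{k+1})+C4^{-k}$, and hence
\[
H_{k+1}\le\frac k{k+3}H_k+C4^{-k}.
\]
Multiplying by $(k+1)(k+2)(k+3)$ and summing shows that $k(k+1)(k+2)H_k$ is bounded.

By (\ref{one}) and the Poincar\'e inequality, the means of $\log u$ over $B_{2^{-k}}$ and $B_{2^{-k-1}}$ differ by at most $C\sqrt{H_k}\le Ck^{-3/2}$. This is summable, so $\log u$ is uniformly bounded at its Lebesgue points.

Now $\mu$ is bounded, and (\ref{hole}) becomes $H(r)\le\vartheta H(2r)+Cr^2$ with $\vartheta<1$. Iteration gives $H(r)\le Cr^{2\alpha}$ for some $\alpha\in(0,1)$. Since $|D^2f|+|\nabla p|\le Ch$, Morrey's lemma shows that $Df$ and $p$ are in $C^\alpha$.
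\end{proof}

\section{Smoothness and reflection}

In this section, we complete the proofs of the results in the introduction.

\begin{proof}[Proof of Theorem A]
By Proposition \ref{holder}, $f\in C^{1,\alpha}\cap W^{2,2}_{loc}$ and $p\in C^\alpha\cap W^{1,2}$. The map $f$ is a local diffeomorphism. It is proper because $f-Lx$ is bounded. Hence it is a covering of $\R^2$, and so a diffeomorphism.

Suppose that $G$ is smooth on $U\times\R^2$, so that $F$ is $C^1$ on $U$. Let $v$, $q$ and $F^s$ be the difference quotients of $f$, $p$ and $F$ with step $s$ in a fixed direction. Let $P^s$ be the corresponding translate of $P$. From (\ref{EL}) and $\det P=1$ we get
\[
\dv(Dv-p\cof Dv-q\cof P^s)=F^s,\qquad\cof(P+P^s):Dv=0 .
\]
Freeze the coefficients at a point where $P=P_0$. The term $p\cof Dv$ drops out, since $\dv\cof Dv=0$. In terms of $w=P_0^{-1}v$, the frozen operator is
\[
(w,q)\mapsto(P_0^TP_0\,\Delta w-\nabla q,\ \dv w).
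\]
This is a system of Stokes type with a positive definite constant matrix, and it has interior Schauder estimates \cite{adn,gm}. The differences between the true and the frozen coefficients are bounded in $C^\alpha$, and are uniformly small on a small ball when $s$ is small. The usual absorption argument therefore bounds $Dv$ and $q$ in $C^\alpha$ on a smaller ball in terms of $\sup|F^s|$, $\|v\|_{W^{1,2}}$ and $\|q\|_{L^2}$. These are bounded independently of $s$. Thus $f\in C^{2,\alpha}$ and $p\in C^{1,\alpha}$ locally in $U$. Differentiating the system and repeating gives smoothness.
\end{proof}

\begin{proof}[Proof of Corollary A]
The class contains $Lx$ and is weakly closed, by the weak continuity of the Jacobian and of traces. The boundary condition gives a Poincar\'e inequality for $f-Lx$. So a minimizer exists by the direct method.

Let $\mathcal G$ be the group generated by the reflections in the sides of $Q$, and let $\Gamma$ be its subgroup of translations. For $\rho\in\mathcal G$ put $\rho'=L\rho L^{-1}$. Extend $f$ and $G$ by
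\[
f(\rho x)=\rho'f(x),\qquad G(\rho x,\rho'y)=G(x,y).
\]
The extended $G$ satisfies the assumptions of \S 1. The admissible maps on $Q$ correspond exactly to the equivariant maps in $\A$, and a local minimizer on $Q$ becomes a local minimizer among these.

Minimality was used twice in the proof of Theorem A. In Proposition \ref{second} it was applied to limits of the flows $g^{(k)}$. These flows can be chosen equivariant, because the map $S$ in Lemma \ref{exist} preserves equivariance by uniqueness for the linear problem. In (\ref{var}) it was applied to $f\circ\Phi_s$, which is equivariant when $\xi$ is $\mathcal G$-invariant. Since $P^T(\Delta f-F)$ is itself invariant, averaging over $\mathcal G/\Gamma$ gives (\ref{var}) for every $\xi$.

The conclusions of Theorem A therefore hold, with $U$ the interior of $Q$. An equivariant diffeomorphism maps the fixed line of each reflection $\rho$ onto that of $\rho'$. Hence $f$ maps $Q$ onto $LQ$.
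\end{proof}

\begin{thebibliography}{99}

\bibitem{af} E. Acerbi and N. Fusco, {\it Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984), 125--145.

\bibitem{adn} S. Agmon, A. Douglis and L. Nirenberg, {\it Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964), 35--92.

\bibitem{ac} B. Andrews and A. Carapetis, {\it A heat flow for diffeomorphisms of flat tori}, arXiv:1609.08317.

\bibitem{ba1} J. M. Ball, {\it Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Rational Mech. Anal. 63 (1977), 337--403.

\bibitem{ba2} J. M. Ball, {\it Some open problems in elasticity}, in Geometry, Mechanics, and Dynamics, Springer, 2002, 3--59.

\bibitem{bop} P. Bauman, N. C. Owen and D. Phillips, {\it Maximum principles and a priori estimates for an incompressible material in nonlinear elasticity}, Comm. Partial Differential Equations 17 (1992), 1185--1212.

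\bibitem{be} J. Bevan, {\it On double-covering stationary points of a constrained Dirichlet problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 391--411.

\bibitem{ck} N. Chaudhuri and A. L. Karakhanyan, {\it On derivation of Euler--Lagrange equations for incompressible energy-minimizers}, Calc. Var. Partial Differential Equations 36 (2009), 627--645.

\bibitem{eg} L. C. Evans and R. F. Gariepy, {\it On the partial regularity of energy-minimizing, area-preserving maps}, Calc. Var. Partial Differential Equations 9 (1999), 357--372.

\bibitem{fmp} I. Fonseca, S. M\"uller and P. Pedregal, {\it Analysis of concentration and oscillation effects generated by gradients}, SIAM J. Math. Anal. 29 (1998), 736--756.

\bibitem{gm} M. Giaquinta and G. Modica, {\it Nonlinear systems of the type of the stationary Navier--Stokes system}, J. Reine Angew. Math. 330 (1982), 173--214.

\bibitem{gt} D. Gilbarg and N. S. Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, second edition, Springer, 1983.

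\bibitem{he} S. Hencl, {\it Ball--Evans approximation problem: recent progress and open problems}, arXiv:2502.01336.

\bibitem{is} T. Iwaniec and C. Sbordone, {\it On the integrability of the Jacobian under minimal hypotheses}, Arch. Rational Mech. Anal. 119 (1992), 129--143.

\bibitem{ka} A. L. Karakhanyan, {\it Sufficient conditions for regularity of area-preserving deformations}, Manuscripta Math. 138 (2012), 463--476.

\bibitem{kr} N. V. Krylov, {\it On equations of minimax type in the theory of elliptic and parabolic equations in the plane}, Math. USSR-Sb. 10 (1970), 1--19.

\bibitem{mms} D. Matthes, R. J. McCann and G. Savar\'e, {\it A family of nonlinear fourth order equations of gradient flow type}, Comm. Partial Differential Equations 34 (2009), 1352--1397.

\bibitem{tw} M.-P. Tsui and M.-T. Wang, {\it Mean curvature flows and isotopy of maps between spheres}, Comm. Pure Appl. Math. 57 (2004), 1110--1126.

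\bibitem{wa} M.-T. Wang, {\it Deforming area preserving diffeomorphism of surfaces by mean curvature flow}, Math. Res. Lett. 8 (2001), 651--661.

\bibitem{wi} K.-O. Widman, {\it H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971), 299--308.

\end{thebibliography}

\end{document}
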